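\documentclass[a4paper,11pt,oneside]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,lettrine}
\usepackage[colorlinks=true]{hyperref}
\KOMAoptions{DIV=12}
\RedeclareSectionCommand[font=\normalfont\bfseries,afterskip=-1em]{subsection}
\setlist[enumerate]{label=(\arabic*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{mainremark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
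\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\rmO}{\mathrm{O}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmS}{\mathrm{S}}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\adet}{\lvert\det\rvert}
\newcommand{\abs}{\lvert\,\cdot\,\rvert}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\res}{res}

\begin{document}

\begin{flushleft}
{\sffamily{\huge The cohomology of $\SL_n(\ZZ)$ in high degrees}\\[.4em]
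The Church--Farb--Putman conjecture and its twisted analogue}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent
\textbf{Abstract:}
The rational cohomology of $\SL_n(\ZZ)$ vanishes above degree $\binom n2$. Church, Farb, and Putman conjectured that it also vanishes in degree $\binom n2-i$ as soon as $n\ge i+2$. We prove this conjecture. We extend it to coefficients in any irreducible algebraic representation, in a range that depends only on the number of distinct entries of the highest weight. For all $n$ and all such coefficients, we also determine the cohomology in degree $\binom n2$ in terms of cusp forms for $\SL_2(\ZZ)$ and $\SL_3(\ZZ)$. The proofs exploit the non-split extensions between Eisenstein series and their residues.
\\[.35em]
\textsf{\textbf{cohomology of arithmetic groups}} {\tiny$\blacksquare$}
\textsf{\textbf{Eisenstein series}} {\tiny$\blacksquare$}
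\textsf{\textbf{Franke filtration}} {\tiny$\blacksquare$}
\textsf{\textbf{cusp forms of level one}}
\\[.15em]
\textsf{\textbf{MSC Primary: 11F75}} {\tiny$\blacksquare$}
\textsf{\textbf{MSC Secondary: 11F11, 11F70, 22E41}}
}

\renewcommand{\contentsname}{}
\setcounter{tocdepth}{2}
\tableofcontents
\vspace{1.5em}

\addcontentsline{toc}{section}{Introduction}
\lettrine[lines=2,nindent=.2em]{\bfseries B}{orel's} stability theorem~\cite{borel-1974} describes the rational cohomology of $\SL_n(\ZZ)$ in degrees that are small compared with $n$. Much less is known at the opposite end. By Borel and Serre~\cite{borel-serre}, the cohomology vanishes above the virtual cohomological dimension
\[
  \nu_n:=\binom n2 .
\]
Church, Farb, and Putman~\cite{cfp-2014} conjectured that the $n-1$ degrees $\nu_n,\nu_n-1,\ldots,\nu_n-n+2$ carry no rational cohomology either. The purpose of this paper is to prove their conjecture, together with a version for twisted coefficients.

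Earlier progress came from Borel--Serre duality, which identifies the cohomology in degree $\nu_n-i$ with the $i$-th homology with coefficients in the Steinberg module. Lee and Szczarba~\cite{lee-szczarba-1976} used generators of this module to settle the case $i=0$. Church and Putman~\cite{church-putman} used a presentation for $i=1$. Br\"uck, Miller, Patzt, Sroka, and Wilson~\cite{bmpsw} found the relations among the relations and settled $i=2$. Each value of $i$ requires one more term of a resolution. We work with automorphic forms instead, which lets us treat all $i$ at once.

Our results use the following notation:
\begin{enumerate}
\item A dominant weight is a weakly decreasing sequence $\lambda\in\ZZ^n$. We write $V_\lambda$ for the irreducible algebraic representation of $\GL_n(\CC)$ of highest weight $\lambda$.
\item We write $r(\lambda)$ for the number of distinct entries of $\lambda$. For example, $r(\lambda)=1$ for the trivial representation, and $r(\lambda)\le2$ for all symmetric powers of $\CC^n$.
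\item We write $\rmS_k$ for the space of cusp forms of weight $k$ for $\SL_2(\ZZ)$.
\end{enumerate}

\begin{maintheorem}\label{thm:main:vanishing}
Let $\lambda\in\ZZ^n$ be a dominant weight and let $i\ge0$. Then
\[
  \rmH^{\nu_n-i}\big(\SL_n(\ZZ),V_\lambda\big)=0
  \qquad\text{if } n\ge i+2+56\,\big(r(\lambda)-1\big).
\]
In particular, we have
\[
  \rmH^{\nu_n-i}\big(\SL_n(\ZZ),\QQ\big)=0
  \qquad\text{if } n\ge i+2 .
\]
\end{maintheorem}

\begin{mainremark}\leavevmode
\begin{enumerate}
\item The second statement is the conjecture of Church, Farb, and Putman. Besides the cases $i\le2$, it was known for $n\le7$ by the computations in~\cite{soule,lee-szczarba-1978,egs}. These also show that there is cohomology for $i=n-1$ if $n\in\{4,6,7\}$. Many further unstable classes are constructed in~\cite{amp,bcgp}.
\item Put $\|\lambda\|=\sum_j(\lambda_j-\lambda_n)$. Vanishing with twisted coefficients was proved for $i=0$ and $n\ge2+\|\lambda\|$ in~\cite{cfp-2019}, and for $i=1$ and $n\ge3+\|\lambda\|$ in~\cite{church-putman}. These ranges are better than ours for small $\lambda$, but they depend on the size of its entries. We have not optimized the constant $56$.
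\end{enumerate}
\end{mainremark}

Before stating our second result, we describe the method. By Franke~\cite{franke-1998}, the cohomology of $\SL_n(\ZZ)$ is the relative Lie algebra cohomology of a space of automorphic forms. This space has a filtration whose quotients are induced from the discrete spectrum of Levi subgroups. Grobner~\cite{grobner} used the filtration to study residual classes in low degrees. In high degrees, it is not enough to estimate the quotients one by one. Already the constant functions have cohomology in degree $\nu_n+n-1$.

What helps is that the space of automorphic forms is not semisimple. For $n=2$, the constants contribute the area form in degree $2$. This class dies, because a nonzero constant is the Laplacian of the function $\log(y|\eta(\tau)|^4)$ from Kronecker's limit formula. We therefore work with subquotients that are large enough to retain such extensions, and small enough to be parabolically induced. One difficulty is that the extensions depend on whether central $L$-values vanish, a phenomenon that is familiar from Harder's work~\cite{harder}. We cannot decide this, but we show that each central value that can interfere costs at most two degrees. There is enough room for this loss, since cusp forms of level one have large weight by a theorem of Chenevier and Lannes~\cite{chenevier-lannes}.

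In the top degree, the same method gives an exact answer. A \emph{tiling} of $\lambda$ is a way to cut it into consecutive subsequences $\mu_1,\ldots,\mu_t$ of length $1$, $2$, or $3$, such that neighboring subsequences of length $1$ are distinct. We set
\[
  \cT(a):=\begin{cases}\CC,&a\text{ even};\\0,&a\text{ odd};\end{cases}
  \qquad
  \cT(a,b):=\rmS_{a-b+2},
  \qquad
  \cT(a,b,c):=\rmH^3_{\mathrm{cusp}}\big(\GL_3(\ZZ),V_{(a,b,c)}\big).
\]

\begin{maintheorem}\label{thm:main:top}
For every dominant weight $\lambda\in\ZZ^n$, we have
\[
  \rmH^{\nu_n}\big(\GL_n(\ZZ),V_\lambda\otimes{\det}^{n-1}\big)
  \;\cong\;
  \bigoplus_{(\mu_1,\ldots,\mu_t)}\cT(\mu_1)\otimes\cdots\otimes\cT(\mu_t),
\]
where the sum runs over the tilings of $\lambda$. The group $\rmH^{\nu_n}(\SL_n(\ZZ),V_\lambda)$ is the direct sum of these spaces for $\lambda$ and for $\lambda+(1,\ldots,1)$.
\end{maintheorem}

\begin{mainremark}\leavevmode
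\begin{enumerate}
\item For $n=2$, Theorem~\ref{thm:main:top} is the Eichler--Shimura theorem. For $n=3$, it agrees with the computation of Bajpai, Harder, Horozov, and Moya Giusti~\cite{bhhm}. Horozov~\cite{horozov} treated a family of coefficients for $n=4$.
\item The space $\cT(a,b,c)$ vanishes unless $a-b=b-c>0$ and $b$ is even. It is the only ingredient for which we have no dimension formula; see~\cite{ash-pollack} for computations.
\item Corollary~\ref{cor:top} gives the sharp form of Theorem~\ref{thm:main:vanishing} for $i=0$: The top cohomology vanishes if $n\ge3r(\lambda)-1$.
\end{enumerate}
\end{mainremark}

Section~\ref{sec:preliminaries} states the results from the literature that we use. In Section~\ref{sec:links}, we define our subquotients and give a criterion for them to be induced. Section~\ref{sec:runs} treats the Eisenstein series that have the constants as a residue. Theorems~\ref{thm:main:vanishing} and~\ref{thm:main:top} are proved in Section~\ref{sec:high-degrees}.

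\section{Preliminaries}\label{sec:preliminaries}

We fix notation for relative Lie algebra cohomology, and then recall the description of automorphic forms on $\GL_n$ in terms of Eisenstein series. From now on, all coefficients are complex.

\subsection{Integral sets}

A finite set $X\subset\RR$ is \emph{integral} if all differences of its elements are integers. Its \emph{hull} is the interval $[\min X,\max X]$. A \emph{gap} of $X$ is a pair of neighboring elements whose difference exceeds $1$, and a \emph{string} is an integral set without gaps. Disjoint strings in the same integral set have disjoint hulls. To a dominant weight we attach the integral set
\[
  X_\lambda:=\big\{\lambda_j+\tfrac{n+1}2-j\,:\,1\le j\le n\big\}.
\]
It has $n$ elements and $r(\lambda)-1$ gaps.

An \emph{inversion} of a sequence of disjoint sets $X_1,\ldots,X_t\subset\RR$ is a pair $(x,y)\in X_j\times X_k$ with $j<k$ and $x<y$. We denote the number of inversions by $\inv(X_1,\ldots,X_t)$.

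\subsection{Codegree}

Let $\fg_n$ be the complexified Lie algebra of $\GL_n(\RR)$, and put $\sgn=\det/\adet$. We normalize infinitesimal characters in such a way that $V_\lambda\otimes\adet^u$ has infinitesimal character $X_\lambda+u$. Let $X$ be an integral set with $n$ elements. A \emph{module of type $X$} is a $(\fg_n,\rmO(n))$-module that is a union of submodules of finite length, all of whose irreducible subquotients have infinitesimal character $X$.

Given such a module $W$, write $X=X_\lambda+u$ with $\lambda$ dominant and $u\in\RR$. We set
\begin{equation}\label{eq:def:h}
  h_i(W;\lambda):=\rmH^{\nu_n-i}\big(\fg_n,\rmO(n);\,W\otimes V_\lambda^\vee\otimes\sgn^{n-1}\adet^{-u}\big),
  \qquad i\in\ZZ .
\end{equation}
The set $X$ determines $\lambda$ up to multiples of $(1,\ldots,1)$. Adding $(1,\ldots,1)$ twists the coefficients by $\sgn$, so there are two coefficient modules for each $X$. The \emph{codegree} of $W$ is
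\[
  \cod W:=\inf\big\{i\,:\,h_i(W;\lambda)\ne0\text{ for some choice of }\lambda\big\}\in\ZZ\cup\{\infty\}.
\]
It can be negative. Twisting $W$ by a real power of $\adet$ changes neither $h_i(W;\lambda)$ nor $\cod W$. A short exact sequence $0\to W'\to W\to W''\to0$ yields exact sequences $h_{i+1}(W'')\to h_i(W')\to h_i(W)\to h_i(W'')$, and therefore
\begin{equation}\label{eq:cod-exact}
  \cod W\ge\min\{\cod W',\cod W''\},
  \qquad
  \cod W'\ge\min\{\cod W,\cod W''-1\}.
\end{equation}

\subsection{Parabolic induction}

We write $W_1\times\cdots\times W_t$ for the normalized induction of $W_1\otimes\cdots\otimes W_t$ from a block upper triangular parabolic subgroup. It is exact in each factor. The next lemma is the standard computation in~\cite[III.2--3]{borel-wallach}, written in our normalization.

\begin{lemma}\label{la:induction}
Let the integral set $X$ be the disjoint union of $X_1,\ldots,X_t$, and let $W_j$ be a module of type $X_j$.
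\begin{enumerate}
\item We have $\cod(W_1\times\cdots\times W_t)\ge\inv(X_1,\ldots,X_t)+\sum_j\cod W_j$.
\item Suppose that there are no inversions, and that $X=X_\lambda+u$. Cut $\lambda$ into consecutive subsequences $\mu_j$ of length $\#X_j$. Then
\[
  h_i(W_1\times\cdots\times W_t;\lambda)\cong
  \bigoplus_{i_1+\cdots+i_t=i}h_{i_1}(W_1;\mu_1)\otimes\cdots\otimes h_{i_t}(W_t;\mu_t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_j=\#X_j$. Let $P=MN$ be the parabolic subgroup, $\delta_P$ its modulus character, and $F$ the coefficient module in~\eqref{eq:def:h}. By Shapiro's lemma, the cohomology of the induced module is the abutment of the Hochschild--Serre spectral sequence
\[
  \rmH^p\Big(\fm,\,M\cap\rmO(n);\;\textstyle\bigotimes_jW_j\otimes\delta_P^{1/2}\otimes\rmH^q(\fn,F)\Big).
\]
By Kostant's theorem, the irreducible summands of $\delta_P^{1/2}\otimes\rmH^\bullet(\fn,F)$ correspond to the ordered partitions $(Y_1,\ldots,Y_t)$ of $X$ with $\#Y_j=n_j$. Such a summand occurs in degree $\dim\fn-\inv(Y_1,\ldots,Y_t)$, and its dual has infinitesimal character $(Y_1,\ldots,Y_t)$. By Wigner's lemma, only the one with $Y_j=X_j$ contributes. It is a tensor product of coefficient modules for the $X_j$. The first claim now follows from the K\"unneth formula and $\nu_n=\dim\fn+\sum_j\nu_{n_j}$.

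If there are no inversions, the relevant summand is $\delta_P^{1/2}\otimes F/\fn F\otimes\bigwedge^{\mathrm{top}}\fn^\vee$. Up to a power of $\adet$, its $j$-th factor is
\[
  V_{\mu_j}^\vee\otimes\sgn^{n-1}\otimes\sgn^{n-n_j}=V_{\mu_j}^\vee\otimes\sgn^{n_j-1}.
\]
This gives the second claim.
\end{proof}

\subsection{Automorphic forms of level one}

Let $\cA(X)$ be the space of automorphic forms on $\GL_n(\QQ)\backslash\GL_n(\bbA)/\GL_n(\widehat\ZZ)$ with generalized infinitesimal character $X$. It is a module of type $X$. We impose no central character. Hence $\cA(X)$ is the tensor product of $\CC[\log\adet]$ with the subspace on which the positive real scalars act by a character. In cohomology, the factor $\CC[\log\adet]$ has the effect of replacing $\fg_n$ by $\fsl_n$.

Franke's theorem~\cite[Theorem~18]{franke-1998} says that automorphic forms compute the cohomology of congruence subgroups. In our notation, it reads
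\begin{equation}\label{eq:franke-comparison}
  h_i\big(\cA(X_\lambda);\lambda\big)\cong\rmH^{\nu_n-i}\big(\GL_n(\ZZ),V_\lambda\otimes{\det}^{n-1}\big).
\end{equation}
Here we have used the transpose inverse automorphism of $\GL_n(\ZZ)$ to pass from $V_\lambda^\vee$ to $V_\lambda$. By~\cite{borel-serre}, both sides vanish for $i<0$. By Shapiro's lemma, $\rmH^{\nu_n-i}(\SL_n(\ZZ),V_\lambda)$ is the direct sum of the groups~\eqref{eq:franke-comparison} for $\lambda$ and $\lambda+(1,\ldots,1)$.

\subsection{Cuspidal data}\label{ssec:cuspidal-data}

A \emph{cuspidal datum} of degree $d$ is a cuspidal automorphic representation $\sigma$ of $\GL_d(\bbA)$ that is unramified at all primes, and whose infinitesimal character $X(\sigma)$ is an integral set with $d$ elements. The cuspidal data of degree $1$ are the $\abs^x$ with $x\in\RR$. We call them \emph{characters}, and $x$ the \emph{exponent}.

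The \emph{center} $c(\sigma)$ is the mean of $X(\sigma)$, and the \emph{width} is $w(\sigma):=\max X(\sigma)-\min X(\sigma)$. The twist $\sigma^0:=\sigma\otimes\adet^{-c(\sigma)}$ has trivial central character. By Clozel's purity lemma~\cite[Lemme~4.9]{clozel}, we have $X(\sigma^0)=-X(\sigma^0)\subset\frac12\ZZ$, and
\begin{equation}\label{eq:archimedean-component}
  \sigma^0_\infty\cong\DS_{a_1}\times\cdots\times\DS_{a_{\lfloor d/2\rfloor}},
\end{equation}
with an additional factor $1$ or $\sgn$ if $d$ is odd. Here the $a_j$ are the positive elements of $X(\sigma^0)$, and $\DS_a$ is the discrete series of $\GL_2(\RR)$ with infinitesimal character $\{a,-a\}$.

Chenevier and Lannes~\cite[Theorem~F]{chenevier-lannes} classified the algebraic cuspidal representations of $\mathrm{PGL}_d$ of level one whose width is at most $22$. Apart from the trivial one, there are five of degree $2$ and widths $11,15,17,19,21$, one of degree $3$ and width $22$, and four of degree $4$ and widths $19,21,21,21$. We only need the following consequence.

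\begin{theorem}[Chenevier--Lannes]\label{thm:width}
A cuspidal datum of degree $2$ has width at least $11$. A cuspidal datum of degree at least $3$ has width at least $19$.
\end{theorem}

\subsection{Segments}

A \emph{segment} of length $m$ and center $c$ is a set of cuspidal data
\[
  S=\big\{\sigma^0\otimes\adet^{c+j}\,:\,j=-\tfrac{m-1}2,-\tfrac{m-3}2,\ldots,\tfrac{m-1}2\big\}
\]
with pairwise disjoint infinitesimal characters. We write $m(S)=m$ and $c(S)=c$, and we let $d(S)$ and $w(S)$ be the degree and the width of $\sigma^0$. The union $X(S)$ of the infinitesimal characters consists of $d(S)$ disjoint strings of $m$ elements. Their midpoints are the numbers $c+a$ with $a\in X(\sigma^0)$.

By M{\oe}glin and Waldspurger~\cite{mw-1989}, every segment is the cuspidal support of a unique twist of a discrete automorphic representation. All unramified discrete representations whose infinitesimal character is an integral set without repetitions arise in this way. We let $\pi(S)$ be the space of vectors of level one in this representation, tensored with $\CC[\log\adet]$. It is a module of type $X(S)$. If $d(S)=1$, then $\pi(S)=\adet^c\,\CC[\log\adet]$. We abbreviate $\pi(\{\sigma\})$ by $\pi(\sigma)$.

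\begin{lemma}\label{la:segment-codegree}
Let $S$ be a segment of degree $d$ and length $m$. If $d=1$, then $\cod\pi(S)\ge1-m$. If $d\ge2$, and $\bar d\in\{0,1\}$ denotes its parity, then
\begin{equation}\label{eq:segment-codegree}
  4\cod\pi(S)\ge d(d-1)m^2-(3d+\bar d)m+4 .
\end{equation}
The right-hand side is zero if $(d,m)\in\{(2,1),(2,2),(3,1)\}$, and positive otherwise.
\end{lemma}

\begin{proof}
Put $n=dm$. The symmetric space of $\SL_n(\RR)$ has dimension $N=\nu_n+n-1$, which settles the case $d=1$.

Let $d\ge2$. Up to a twist, the archimedean component of the discrete representation is the product of the Speh representations of $\GL_{2m}(\RR)$ attached to the factors in~\eqref{eq:archimedean-component}, and of a character of $\GL_m(\RR)$ if $d$ is odd. By~\cite{speh-1983}, it is cohomologically induced from a character of $\GL_m(\CC)^{\lfloor d/2\rfloor}\times\GL_m(\RR)^{\bar d}$. Modulo the positive scalars, the symmetric space of this group has dimension $N'=\frac12(dm^2+\bar dm)-1$. By~\cite[Theorem~5.5]{vogan-zuckerman}, the cohomology lies in the degrees between $\frac12(N-N')$ and $\frac12(N+N')$. Hence $\cod\pi(S)\ge\nu_n-\frac12(N+N')$, which is~\eqref{eq:segment-codegree}.

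The right-hand side of~\eqref{eq:segment-codegree} equals $2(m-1)(m-2)$ for $d=2$, and $2(m-1)(3m-2)$ for $d=3$. It is at least $4$ for $d\ge4$.
\end{proof}

\subsection{Constant terms}

Let $o=(\sigma_1,\ldots,\sigma_t)$ be a sequence of cuspidal data such that $X$ is the disjoint union of the $X(\sigma_j)$. Given $f\in\cA(X)$, we denote by
\[
  f_o\in I(o):=\pi(\sigma_1)\times\cdots\times\pi(\sigma_t)
\]
the corresponding component of the cuspidal projection of its constant term. The map $f\mapsto f_o$ is a module homomorphism, and a form vanishes if all of its components do; see~\cite[I.3]{mw-1995}. An element of $\pi(S)$ has at most one nonzero component. It belongs to the sequence that lists $S$ in order of increasing centers~\cite{mw-1989}.

\subsection{Eisenstein series}

An \emph{arrangement} is a sequence of segments $\alpha=(S_1,\ldots,S_t)$ such that $X$ is the disjoint union of the $X(S_j)$. It is \emph{dominant} if $c(S_1)\ge\cdots\ge c(S_t)$. Let $o(\alpha)$ be the sequence that lists $S_1,\ldots,S_t$ one after the other, each in order of increasing centers. The constant term embeds
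\[
  I(\alpha):=\pi(S_1)\times\cdots\times\pi(S_t)
\]
into $I(o(\alpha))$.

Twist the $j$-th discrete representation by $\adet^{s_j}$, where $s\in\CC^t$. Then $I(\alpha)$ is the span of the derivatives $D\phi_s|_{s=0}$ of flat sections $\phi_s$, where $D$ is a differential operator in $s$ with constant coefficients. Let $\alpha$ be dominant. Following~\cite{franke-1998}, we define a linear map $E_\alpha:I(\alpha)\to\cA(X)$ by sending $D\phi_s|_{s=0}$ to the main value of $DE(\phi_s)$, where $E(\phi_s)$ is the Eisenstein series. The main value is the constant term of the Laurent expansion along a fixed generic line through $0$ in the hyperplane $\sum_j\#X(S_j)\,s_j=0$. The map $E_\alpha$ commutes with $\rmO(n)$, but in general not with $\fg_n$.

We use the formula for the constant terms of Eisenstein series; see~\cite{mw-1995,bernstein-lapid}. The cuspidal components of $E(\phi_s)$ are indexed by the shuffles of the segments, each listed in increasing order, and they are given by standard intertwining operators. Since our cuspidal data are pairwise distinct, different shuffles yield different sequences $o$ at $s=0$. For $v\in I(\alpha)$, we thus have:
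\begin{enumerate}[label=(E\arabic*)]
\item\label{it:E1} The component $E_\alpha(v)_o$ vanishes, unless $o$ is an ordering of $S_1\cup\cdots\cup S_t$ in which every $S_j$ appears in increasing order.
\item\label{it:E2} We have $E_\alpha(v)_{o(\alpha)}=v$.
\item\label{it:E3} Let $\beta$ be a permutation of $\alpha$. Suppose that the intertwining operator from $\alpha$ to $\beta$ and its inverse are holomorphic at $s=0$ on vectors of level one. Then $v\mapsto E_\alpha(v)_{o(\beta)}$ is a bijection from $I(\alpha)$ to $I(\beta)$.
\end{enumerate}
An arrangement $\beta$ is called \emph{good} if it satisfies the hypothesis of~\ref{it:E3} for some dominant $\alpha$. Dominant arrangements are good.

\begin{theorem}[Franke]\label{thm:spanning}
Consider all sets of segments $\{S_1,\ldots,S_t\}$ such that $X$ is the disjoint union of the $X(S_j)$. For each of them, choose one dominant arrangement $\alpha$. Then the spaces $E_\alpha(I(\alpha))$ span $\cA(X)$.
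\end{theorem}

This is part of~\cite[Theorem~14]{franke-1998}, combined with~\cite{mw-1989}. The case of $\GL_n$ is spelled out in~\cite{grbac-grobner}. Franke constructs a finite filtration, and identifies its quotients by means of main values with colimits of the $I(\alpha)$ for dominant $\alpha$. The colimits are taken over a groupoid whose morphisms permute segments of equal center. Hence one arrangement of each set suffices.

\section{Open and closed links}\label{sec:links}

Since our infinitesimal characters are regular, Franke's filtration can be replaced by one that is indexed by the subsets of a finite set. In this section, we construct it and study its subquotients.

\begin{definition}
A \emph{support} for an integral set $X$ is a set $\Sigma$ of cuspidal data such that $X=X(\Sigma)$ is the disjoint union of their infinitesimal characters. We let $\cA(\Sigma)$ be the module of all $f\in\cA(X)$ such that $f_o=0$ unless $o$ is an ordering of $\Sigma$.

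A \emph{link} of $\Sigma$ is a subset $\{\sigma,\sigma\otimes\adet^{-1}\}\subseteq\Sigma$. We call $\sigma$ its upper member, and the other element its lower member. The set of links is denoted by $L(\Sigma)$. Given an ordering $o$ of $\Sigma$, we let $J(o)$ be the set of links whose lower member precedes the upper one.
\end{definition}

The subsets $J\subseteq L(\Sigma)$ correspond bijectively to the partitions of $\Sigma$ into segments: The \emph{segments of $J$} are the connected components of the graph with vertices $\Sigma$ and edges $J$. For every $J$, choose a dominant arrangement $\alpha_J$ of its segments. If a link joins two different segments, then the one that contains its upper member has the larger center. Therefore, we have
\begin{equation}\label{eq:J-of-dominant}
  J(o(\alpha_J))=J .
\end{equation}

\subsection{Subquotients of the space of automorphic forms}

A family $\cU$ of subsets of $L(\Sigma)$ is an \emph{upper family} if it is closed under passing to supersets. It gives rise to the submodule
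\[
  \cA(\Sigma)^\cU:=\big\{f\in\cA(\Sigma)\,:\,f_o=0\text{ whenever }J(o)\notin\cU\big\}.
\]
The first part of the next statement is the usual decomposition along cuspidal supports~\cite{franke-schwermer}.

\begin{proposition}\label{prop:decomposition}
We have $\cA(X)=\bigoplus_\Sigma\cA(\Sigma)$, where $\Sigma$ runs over the supports for $X$. For every upper family $\cU$, we have a decomposition of vector spaces
\begin{equation}\label{eq:decomposition}
  \cA(\Sigma)^\cU=\bigoplus_{J\in\cU}E_{\alpha_J}\big(I(\alpha_J)\big).
\end{equation}
If $J$ is minimal in $\cU$, then $f\mapsto f_{o(\alpha_J)}$ induces an isomorphism of modules from $\cA(\Sigma)^\cU/\cA(\Sigma)^{\cU\setminus\{J\}}$ to $I(\alpha_J)$.
\end{proposition}

\begin{proof}
The sum of the $\cA(\Sigma)$ is direct, since a form is determined by its components. By Theorem~\ref{thm:spanning} and~\ref{it:E1}, it equals $\cA(X)$, and every $f\in\cA(\Sigma)$ can be written as $\sum_JE_{\alpha_J}(v_J)$.

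Property~\ref{it:E1} says that $E_{\alpha_J}(v_J)_o=0$ unless $J\subseteq J(o)$. So the right-hand side of~\eqref{eq:decomposition} is contained in the left-hand side. Now let $J$ be minimal subject to $v_J\ne0$. Then~\ref{it:E1}, \ref{it:E2}, and~\eqref{eq:J-of-dominant} show that $f_{o(\alpha_J)}=v_J$. Hence the sum is direct. Moreover, if $f\in\cA(\Sigma)^\cU$, then every such $J$ lies in $\cU$, and so do its supersets. This proves~\eqref{eq:decomposition}. The same computation of $f_{o(\alpha_J)}$ gives the last claim.
\end{proof}

\begin{definition}
Let $C$ and $O$ be disjoint subsets of $L(\Sigma)$. We call the links in $C$ \emph{closed}, those in $O$ \emph{open}, and all others \emph{free}. A set $J$ is \emph{compatible} if $C\subseteq J$ and $J\cap O=\emptyset$. We set
\[
  \cA(\Sigma;C,O):=\cA(\Sigma)^\cU\big/\cA(\Sigma)^{\cU'},
  \quad\text{where }
  \cU=\{J:C\subseteq J\},\;
  \cU'=\{J\in\cU:J\cap O\ne\emptyset\}.
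\]
\end{definition}

We have $\cA(\Sigma;\emptyset,\emptyset)=\cA(\Sigma)$. If no link is free, then $\cA(\Sigma;C,O)\cong I(\alpha_C)$. By~\eqref{eq:decomposition}, every free link $\ell$ yields an exact sequence
\begin{equation}\label{eq:link-sequence}
  0\longrightarrow\cA(\Sigma;C\cup\{\ell\},O)\longrightarrow\cA(\Sigma;C,O)\longrightarrow\cA(\Sigma;C,O\cup\{\ell\})\longrightarrow0 .
\end{equation}

\begin{example}
The support $\{\abs^{1/2},\abs^{-1/2}\}$ has one link. Closing it, we obtain the module $\CC[\log\adet]$. Opening it, we obtain the principal series that contains the function $y$ on the upper half plane, together with its derivatives with respect to $s$. The preimage $-\frac3\pi\log(y|\eta(\tau)|^4)$ of $y$ is not harmonic, and~\eqref{eq:link-sequence} does not split.
\end{example}

\subsection{Factorization}

The goal of this subsection is to recognize $\cA(\Sigma;C,O)$ as an induced module.

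\begin{proposition}\label{prop:factorization}
Let $\Sigma$ be the disjoint union of $\Sigma_1,\ldots,\Sigma_t$. Assume that:
\begin{enumerate}
\item Every link that joins two different parts is open, and its upper member lies in the earlier part.
\item For every compatible $J$, the segments of $J$ in each $\Sigma_j$ have a dominant arrangement such that the concatenation $\beta_J$ of these arrangements is good.
\end{enumerate}
Then, with $C_j=C\cap L(\Sigma_j)$ and $O_j=O\cap L(\Sigma_j)$, we have
\[
  \cA(\Sigma;C,O)\cong\cA(\Sigma_1;C_1,O_1)\times\cdots\times\cA(\Sigma_t;C_t,O_t).
\]
The second assumption holds if $X(\Sigma_1),\ldots,X(\Sigma_t)$ has no inversions.
\end{proposition}

\begin{proof}
Put $T=\cA(\Sigma_1)\times\cdots\times\cA(\Sigma_t)$. Take the constant term along the parabolic subgroup with block sizes $\#X(\Sigma_j)$, and project to the supports $\Sigma_j$ by Proposition~\ref{prop:decomposition}. This defines a module homomorphism $\psi:\cA(\Sigma)\to T$. An element $g\in T$ has a component $g_o\in I(o)$ for every concatenation $o$ of orderings $o_j$ of the $\Sigma_j$. By the transitivity of constant terms, we have $\psi(f)_o=f_o$. By the first assumption, we have $J(o)=\bigcup_jJ(o_j)$.

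Given an upper family $\cV$, let $T^\cV$ consist of all $g$ such that $g_o=0$ whenever $J(o)\notin\cV$. Then $\psi$ maps $\cA(\Sigma)^\cV$ to $T^\cV$. The decompositions~\eqref{eq:decomposition} for the $\Sigma_j$ are equivariant for the orthogonal groups. They therefore induce a decomposition of $T$, indexed by the subsets of $\bigcup_jL(\Sigma_j)$, with the analogues of~\ref{it:E1} and~\ref{it:E2}. So the proof of Proposition~\ref{prop:decomposition} applies to $T$. In particular, $T^\cU/T^{\cU'}$ is the induced module in the statement.

We pass from $\cU'$ to $\cU$ by adding the compatible sets $J$ one at a time, starting with the largest ones. This filters both $\cA(\Sigma;C,O)$ and $T^\cU/T^{\cU'}$. Choose $\alpha_J$ to be a dominant arrangement that shows that $\beta_J$ is good. The map that $\psi$ induces on the quotients for $J$ is
\[
  I(\alpha_J)\longrightarrow I(\beta_J),\qquad v\longmapsto E_{\alpha_J}(v)_{o(\beta_J)} .
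\]
It is bijective by~\ref{it:E3}, and we obtain the desired isomorphism.

Finally, the center of a segment in $\Sigma_j$ lies in the hull of $X(\Sigma_j)$. If there are no inversions, then $\beta_J$ is therefore dominant.
\end{proof}

\subsection{Moving characters past cusp forms}

We also need good arrangements that are not dominant. They are provided by the next lemma, which is the place where central $L$-values enter. The \emph{ends} of a string $Y$ are the two numbers $\min Y-\frac12$ and $\max Y+\frac12$.

\begin{lemma}\label{la:exchange}
Let $B$ be a segment of degree at least $2$, and let $S$ be a segment of characters. Assume that:
\begin{enumerate}
\item The set $X(S)$ lies in a string $Y$ whose hull contains $c(B)$. The union $Y\cup X(B)$ is disjoint and integral.
\item Both ends of $X(S)$ have distance greater than $\frac12(m(B)-1)$ from $c(B)$.
\end{enumerate}
Then the intertwining operator from $(S,B)$ to $(B,S)$ and its inverse are holomorphic at $s=0$ on vectors of level one.
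\end{lemma}

\begin{proof}
Write the elements of $B$ as $\sigma^0\otimes\adet^{c_j}$. Each of the strings that constitute $X(B)$ lies entirely above or entirely below $Y$. Since $c(B)$ is in the hull of $Y$, none of them has midpoint $c(B)$, and so $d(B)$ is even. Moreover, for every positive $a\in X(\sigma^0)$, the string with midpoint $c(B)+a$ lies above $Y$, and the one with midpoint $c(B)-a$ lies below it. Thus
\begin{equation}\label{eq:between}
  |x-c_j|<a\qquad\text{for all $x\in X(S)$ and all $j$.}
\end{equation}

Embed the induced representations into those induced from cuspidal data. Our operator then becomes the restriction of a product of operators, each of which moves one $\abs^x$ past one element of $B$. Put $z=s_1-s_2$. By the Gindikin--Karpelevich formula, such a factor acts on vectors of level one as a nonzero constant times
\[
  \frac{\Lambda(x-c_j+z)}{\Lambda(x-c_j+1+z)}\;N_\infty(x-c_j+z).
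\]
Here $\Lambda$ is the completed standard $L$-function of the contragredient of $\sigma^0$, and $N_\infty$ is the normalized intertwining operator at the real place~\cite{arthur}.

By~\eqref{eq:archimedean-component}, $N_\infty$ is a product of normalized operators for the representations $\abs^u\times\DS_a$. They are holomorphic and unitary at $u=0$. For real $u\ne0$, either the operator or its inverse is evaluated in the positive chamber, where it is holomorphic and nonzero. By Speh's criterion~\cite{speh-1981}, $\abs^u\times\DS_a$ is irreducible unless $|u|-a$ is a positive integer. In view of~\eqref{eq:between}, all these operators are therefore holomorphic and invertible at $z=0$.

It remains to consider the scalars. Let $y_-<y_+$ be the ends of $X(S)$. The product over $x$ telescopes, and we are left with
\[
  \prod_j\frac{\Lambda(\frac12+y_--c_j+z)}{\Lambda(\frac12+y_+-c_j+z)} .
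\]
The function $\Lambda$ is entire, and its zeros have real part strictly between $0$ and $1$; see~\cite{godement-jacquet,jacquet-shalika}. The numbers $y_\pm-c_j$ lie in $\frac12\ZZ$, and they are nonzero by the second assumption. So the product is holomorphic and nonzero at $z=0$. This shows that the operator is holomorphic at $z=0$, and that the same holds for its inverse, which is the intertwining operator from $(B,S)$ to $(S,B)$.
\end{proof}

\section{Runs of characters}\label{sec:runs}

A \emph{run} is a set of characters whose exponents form a string. We view it as a support, and we number its links $\ell_1,\ell_2,\ldots$ starting from the largest exponent. The goal of this section is to bound the codegree of the associated modules.

\begin{proposition}\label{prop:runs}
Let $\Sigma$ be a run of $n$ characters, and let $C\subseteq L(\Sigma)$. Then
\[
  \cod\cA(\Sigma;C,\emptyset)\ge n-1-2\,\#C .
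\]
\end{proposition}

\begin{remark}
The case $C=\emptyset$ concerns the summand of the cohomology of $\SL_n(\ZZ)$ that has the Hecke eigenvalues of the constant function. Franke~\cite{franke-2008} computed this summand by means of the compact dual symmetric space, and we claim no novelty for this case. We only need a bound on the degrees, for which we give a direct proof.
\end{remark}

Before we prove Proposition~\ref{prop:runs}, we treat a case in which only one link is free.

\subsection{Invariant forms}\label{ssec:invariant-forms}

Put $\cH_n:=\rmH^\bullet(\fsl_n,\SO(n);\CC)$. This is the cohomology ring of $\mathrm{SU}(n)/\SO(n)$, and it satisfies Poincar\'e duality in degree $N=\nu_n+n-1$. Let $\cH_n^\pm$ be the eigenspaces of $\rmO(n)/\SO(n)$. By Borel~\cite{borel-1953}, we have
\[
  \cH_n^+=\bigwedge\big\langle x_{4j+1}:3\le2j+1\le n\big\rangle,
  \qquad
  \cH_n^-=\begin{cases}e_n\,\cH_n^+\cong\cH_n^+,&n\text{ even};\\0,&n\text{ odd}.\end{cases}
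\]
The class $x_{4j+1}$ is given by the alternating trace form of degree $4j+1$ on symmetric matrices, and $e_n$ is the Euler class in degree $n$. The group $\rmO(n)$ acts on the top degree by $\sgn^{n-1}$.

Given $0<k<n$, put $\fm^1=\fsl_k\oplus\fsl_{n-k}$ and $K^1=\rmS(\rmO(k)\times\rmO(n-k))$. There is a restriction map
\[
  \res_k:\cH_n\longrightarrow\rmH^\bullet(\fm^1,K^1;\CC)
  =(\cH_k^+\otimes\cH_{n-k}^+)\oplus(\cH_k^-\otimes\cH_{n-k}^-).
\]
Suppose that $k\in\{1,2\}$. Then $\res_k$ sends $x_{4j+1}$ to the class of the same name in $\cH_{n-k}$, which is zero if $2j+1>n-k$. If $k=2$ and $n$ is even, it sends $e_n$ to $e_2\otimes e_{n-2}$. In particular, $\res_k$ is surjective.

The kernel of $\res_1$ in $\cH_n^+$ is zero for even $n$, and it is generated by $x_{2n-1}$ for odd $n$. The kernel of $\res_2$ in $\cH_n^-$ is zero for odd $n$, and it is generated by $e_nx_{2n-3}$ for even $n$. Hence
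\begin{equation}\label{eq:kernel-degrees}
  \cH_n^+\cap\ker\res_1\quad\text{and}\quad\cH_n^-\cap\ker\res_2
  \quad\text{vanish in degrees less than $2n-1$.}
\end{equation}

\subsection{One free link}

The next lemma generalizes the observation on Kronecker's limit formula that we made in the introduction.

\begin{lemma}\label{la:one-free-link}
Let $\epsilon\in\{0,1\}$ and $k=1+\epsilon$. Let $\Sigma$ be a run of $n>k$ characters, and put $\cE_n:=\cA(\Sigma;L(\Sigma)\setminus\{\ell_k\},\emptyset)$. Then $h_i(\cE_n;(\epsilon,\ldots,\epsilon))=0$ for all $i<n$.
\end{lemma}

\begin{proof}
After twisting, we can assume that the exponents are symmetric about $0$. We remove the factor $\CC[\log\adet]$ from all modules, and write $\rmH^\bullet$ for $(\fsl_n,\SO(n))$-cohomology. Then~\eqref{eq:link-sequence} becomes
\[
  0\longrightarrow\CC\longrightarrow\cE_n\longrightarrow I\longrightarrow0 .
\]
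Here $I$ is the unnormalized induction of $\delta_P\,\CC[\log\delta_P]$ from the parabolic subgroup $P$ with block sizes $k$ and $n-k$. The group that we have to compute is the $\sgn^{n-1+\epsilon}$-eigenspace of $\rmH^{\nu_n-i}(\cE_n)$. The connecting homomorphism $\partial:\rmH^q(I)\to\cH_n^{q+1}$ commutes, up to sign, with cup products by $\cH_n$.

We first describe $\rmH^\bullet(I)$. As in the proof of Lemma~\ref{la:induction}, we have
\[
  \rmH^q(I)\cong\rmH^{q-\dim\fn}(\fm^1,K^1;\omega),
\]
where $\omega$ is the character of $K^1$ on $\bigwedge^{\mathrm{top}}\fn$. Shapiro's isomorphism and the Hochschild--Serre spectral sequence respect cup products, so $\cH_n$ acts through $\res_k$. As a representation of $K^1$, the space $\fsl_n/\mathfrak{so}_n$ is the direct sum of $\fm^1/\mathrm{Lie}(K^1)$, of $\fn$, and of a trivial line. Since $K^1\subset\SO(n)$, it follows that $\omega$ is also the orientation character of $\fm^1/\mathrm{Lie}(K^1)$. By Poincar\'e duality, $\rmH^{N-1}(I)$ is thus one-dimensional, and the cup product into it is a perfect pairing between $\rmH^\bullet(\fm^1,K^1;\CC)$ and $\rmH^\bullet(I)$.

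Next, we show that $\partial$ is nonzero on $\rmH^{N-1}(I)$. Let $E(z)$ be the spherical Eisenstein series attached to the function $\delta_P^{1+z}$. It has a simple pole at $z=0$, whose residue is a nonzero constant. The constant term $E_0$ of its Laurent expansion is a main value, and so it lies in $\cE_n$. The Casimir element $\Omega$ acts on $E(z)$ by a nonzero multiple of $z(z+1)$. Hence $\Omega E_0$ is a nonzero constant, and $\CC\subseteq\fsl_n\,\cE_n$. Now $\rmH^N(W)=W/\fsl_nW$ for every module $W$. Therefore, $\cH_n^N\to\rmH^N(\cE_n)$ is zero, and $\partial:\rmH^{N-1}(I)\to\cH_n^N$ is bijective.

Let $x\in\cH_n^{N-q}$ and $u\in\rmH^{q-1}(I)$. Then $x\cup\partial u=\pm\partial(\res_k(x)\cup u)$. By the previous two paragraphs, this vanishes for all $u$ if and only if $\res_k(x)=0$. Since $\res_k$ is surjective, it vanishes for all $x$ only if $u=0$. So $\partial$ is injective, and $\rmH^q(\cE_n)=\cH_n^q/\partial\rmH^{q-1}(I)$ is dual to $\cH_n^{N-q}\cap\ker\res_k$.

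Take $q=\nu_n-i$. The $\sgn^{n-1+\epsilon}$-eigenspace of $\rmH^q(\cE_n)$ is dual to the $\sgn^\epsilon$-eigenspace of $\ker\res_k$ in degree $i+n-1$. By~\eqref{eq:kernel-degrees}, it vanishes for $i<n$.
\end{proof}

\subsection{Arbitrary runs}

Cutting a run into an upper and a lower part creates no inversions. We can therefore apply Proposition~\ref{prop:factorization} and Lemma~\ref{la:induction}(2) at every open link.

\begin{proof}[Proof of Proposition~\ref{prop:runs}]
We start with $C=\emptyset$. Fix $\epsilon\in\{0,1\}$, put $k=1+\epsilon$, and abbreviate $h_i(\,\cdot\,;(\epsilon,\ldots,\epsilon))$ by $h_i$. Write $\cA_n$ for the module $\cA(\Sigma)$ of a run of $n$ characters, which is unique up to twist. We show by induction on $n$ that $h_i(\cA_n)=0$ for $i<n-1$. This is clear for $n=1$, and we assume that $n\ge2$.

If $\epsilon=1$, then all $h_i(\cA_1)$ vanish, because $\rmO(1)$ acts by $\sgn$ on the coefficients. So all $h_i$ of $\cA(\Sigma;\emptyset,\{\ell_1\})\cong\cA_1\times\cA_{n-1}$ vanish as well. In this case, we can close $\ell_1$ without changing the cohomology, and we do so. If in addition $n=2$, we are left with $\cH_2^+=\CC$. It lies in degree $0=\nu_2-1$, as required.

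It remains to treat $n>k$. We leave $\ell_k$ free. We apply~\eqref{eq:link-sequence} to $\ell_{k+1}$, then to $\ell_{k+2}$ in the resulting submodule, and so on. This yields a filtration with one quotient for each $b$ with $k<b\le n$. In it, the links $\ell_{k+1},\ldots,\ell_{b-1}$ are closed, and $\ell_b$ is open if $b<n$. These quotients are $\cE_b\times\cA_{n-b}$ for $b<n$, and $\cE_n$. By Lemma~\ref{la:one-free-link} and the induction hypothesis, their $h_i$ vanish for $i<b+(n-b-1)$ and for $i<n$, respectively. This settles the case $C=\emptyset$.

We continue by induction on $\#C$. Given $\ell\in C$, put $C'=C\setminus\{\ell\}$ and consider the exact sequence
\[
  0\longrightarrow\cA(\Sigma;C,\emptyset)\longrightarrow\cA(\Sigma;C',\emptyset)\longrightarrow\cA(\Sigma;C',\{\ell\})\longrightarrow0 .
\]
The middle term has codegree at least $n-1-2\,\#C'$. The last term is induced from two runs, and so it has codegree at least $n-2-2\,\#C'$. By~\eqref{eq:cod-exact}, the first term has codegree at least $n-3-2\,\#C'=n-1-2\,\#C$.
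\end{proof}

\section{Cohomology in high degrees}\label{sec:high-degrees}

In this section, we fix a dominant weight $\lambda\in\ZZ^n$ and a support $\Sigma$ for $X=X_\lambda$. We write $r=r(\lambda)$. By~\eqref{eq:franke-comparison} and Proposition~\ref{prop:decomposition}, Theorem~\ref{thm:main:vanishing} follows from the next statement.

\begin{theorem}\label{thm:codegree}
We have $\cod\cA(\Sigma)\ge n-1-56(r-1)$.
\end{theorem}

We prove it in Sections~\ref{ssec:blocks} and~\ref{ssec:counting}. Section~\ref{ssec:top} contains the proof of Theorem~\ref{thm:main:top}.

\subsection{Blocks and pieces}\label{ssec:blocks}

We choose $C$ and $O$ in two steps.
\begin{enumerate}
\item Declare every link between cuspidal data of degree at least $2$ to be either open or closed. The closed ones join these data into segments, which we call \emph{blocks}.
\item The \emph{position} of a link $\{\abs^x,\abs^{x-1}\}$ is $x-\frac12$. Such a link is \emph{marked} by a block $B$ if its position has distance at most $\frac12(m(B)-1)$ from $c(B)$. Declare every marked link to be either open or closed.
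\end{enumerate}
All other links remain free. We call the resulting pairs $(C,O)$ \emph{adapted}. By~\eqref{eq:link-sequence}, $\cA(\Sigma)$ has a finite filtration whose quotients are the modules $\cA(\Sigma;C,O)$ for adapted pairs. We fix one of these pairs.

Cut the maximal runs in $\Sigma$ at their open links, and call the resulting runs \emph{pieces}. Then $\Sigma$ is the disjoint union of its blocks and pieces. Inside a piece, all marked links are closed and all other links are free.

\begin{proposition}\label{prop:blocks-and-pieces}
The blocks $B$ and pieces $Q$ can be ordered in such a way that $\cA(\Sigma;C,O)$ is the product, in this order, of the modules $\pi(B)$ and $\cA(Q;C\cap L(Q),\emptyset)$.
\end{proposition}

\begin{proof}
Given a piece $Q$, let $\tau(Q)$ be the center of the uppermost segment of $C$ in $Q$. For any compatible $J$, every segment of $J$ in $Q$ has center at most $\tau(Q)$. We order blocks and pieces by weakly decreasing values of $c(B)$ and $\tau(Q)$. In case of a tie, blocks come first. The pieces then appear in order of decreasing exponents, and the first assumption of Proposition~\ref{prop:factorization} holds.

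Let $J$ be compatible. We have to show that $\beta_J$ is good. The only pairs of segments that violate dominance in $\beta_J$ consist of a segment $S$ in a piece $Q$ and of a block $B$ with
\begin{equation}\label{eq:out-of-order}
  c(S)<c(B)<\tau(Q).
\end{equation}
We reach a dominant arrangement by successive exchanges of neighbors of this kind. So it suffices to check the assumptions of Lemma~\ref{la:exchange} for such a pair. The first one holds with $Y=X(Q)$.

Each end of $X(S)$ is either an end of $X(Q)$ or the position of a link of $Q$ outside of $J$. Such a link is not marked. It thus remains to show that the distance $u$ from $c(B)$ to the nearer end of $X(Q)$ exceeds $\frac12(m(B)-1)$.

Suppose that it does not. Then all links with position strictly between $c(B)-u$ and $c(B)+u$ are marked links of $Q$, and hence they are closed. If $c(B)-u$ is the lower end of $X(Q)$, then the lowest segment of $J$ in $Q$ has its upper end at or above $c(B)+u$. Its center is at least $c(B)$, and so $c(S)\ge c(B)$. If $c(B)+u$ is the upper end of $X(Q)$, we find in the same way that $\tau(Q)\le c(B)$. Both conclusions contradict~\eqref{eq:out-of-order}.
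\end{proof}

\subsection{Counting inversions}\label{ssec:counting}

We consider inversions with respect to the order in Proposition~\ref{prop:blocks-and-pieces}. To each block $B$ we attach three numbers:
\begin{enumerate}
\item We let $\iota(B)$ be the number of inversions between $B$ and the pieces, plus half the number of inversions between $B$ and the other blocks.
\item We let $\rho(B)$ be the number of maximal runs in $\Sigma$ whose largest exponent $x$ satisfies $x+1\in X(B)$.
\item We let $\kappa(B)$ be the number of links that are marked by $B$.
\end{enumerate}
Write $d=d(B)$ and $m=m(B)$. Since $X(B)$ consists of $d$ strings, we have $\rho(B)\le d$. Clearly, $\kappa(B)\le m$. If $d$ is odd, then one of the strings has midpoint $c(B)$, and so $B$ marks no link. We record that
\begin{equation}\label{eq:rho-kappa}
  \rho(B)\le d,\qquad\kappa(B)\le(1-\bar d)\,m .
\end{equation}
The contribution of $B$ to the codegree is measured by
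\[
  \Phi(B):=\cod\pi(B)+\iota(B)-dm-\rho(B)-2\kappa(B).
\]

\begin{lemma}\label{la:counting}
If the hull of $X(B)$ contains no gap of $X$, then $\Phi(B)\ge0$. If $B_1,\ldots,B_t$ are distinct blocks whose hulls contain a common gap of $X$, then $\sum_j\Phi(B_j)\ge-55$.
\end{lemma}

\begin{proof}
Suppose that the hull of $X(B)$ contains no gap, and put $w=w(B)$. The hull then contains $w+m$ elements of $X$, of which $w-(d-1)m$ do not belong to $X(B)$. Each of these has at least $m$ elements of $X(B)$ above it and at least $m$ below it. It thus forms at least $m$ inversions with $B$, whatever the order is.

At least $\rho(B)-1+\kappa(B)$ of these elements are exponents of characters. Indeed, the largest exponents of the runs counted by $\rho(B)$ lie in the hull, with the possible exception of $\min X(B)-1$. The exponents of the lower members of the links marked by $B$ also lie in the hull, and none of them is the largest exponent of a maximal run. We conclude that
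\[
  2\iota(B)\ge m\big(w-(d-1)m\big)+\rho(B)-1+\kappa(B).
\]
Together with~\eqref{eq:segment-codegree}, \eqref{eq:rho-kappa}, and $m\ge1$, this yields
\begin{align*}
  4\Phi(B)
  &\ge4\cod\pi(B)+2m\big(w-(d-1)m\big)-4dm-2\rho(B)-2-6\kappa(B)\\
  &\ge(d-1)(d-2)m^2+(2w-7d-6)m-2(d-1)\\
  &\ge m\big((d-6)^2+2w-38\big).
\end{align*}
By Theorem~\ref{thm:width}, we have either $d=2$ and $w\ge11$, or $w\ge19$. In both cases, the last expression is non-negative.

For the second claim, we only use~\eqref{eq:segment-codegree} and~\eqref{eq:rho-kappa}. They show that every block satisfies
\[
  4\big(\Phi(B)-\iota(B)\big)\ge d(d-1)m^2-(7d+8)m-4(d-1)\ge2m^2-42m .
\]
To check the last inequality, note that the difference of its two sides is
\[
  (d^2-d-2)m^2+(34-7d)m-4(d-1)\ge m(d-6)^2 .
\]
Put $m_j=m(B_j)$ and $M=\sum_jm_j$. The set $X(B_j)$ has at least $m_j$ elements on either side of the common gap. So there are at least $m_jm_k$ inversions between $B_j$ and $B_k$, and we obtain
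\[
  \sum_j\Phi(B_j)\ge\sum_j\frac{m_j^2-21m_j}2+\sum_{j<k}m_jm_k=\frac{M(M-21)}2\ge-55 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:codegree}]
By~\eqref{eq:cod-exact}, it suffices to bound the codegree of $\cA(\Sigma;C,O)$ for an adapted pair. There are $n-\sum_Bd(B)m(B)$ characters in $\Sigma$. Let $R$ be the number of maximal runs. The largest exponent $x$ of such a run satisfies either $x+1\notin X$, which holds for exactly $r$ elements of $X$, or $x+1\in X(B)$ for some block $B$. Hence $R\le r+\sum_B\rho(B)$.

The number of pieces is $R$ plus the number of open marked links. Proposition~\ref{prop:runs} therefore gives
\[
  \sum_Q\cod\cA\big(Q;C\cap L(Q),\emptyset\big)\ge n-\sum_Bd(B)m(B)-R-2\sum_B\kappa(B).
\]
There are at least $\sum_B\iota(B)$ inversions. By Proposition~\ref{prop:blocks-and-pieces} and Lemma~\ref{la:induction}(1), we find that
\[
  \cod\cA(\Sigma;C,O)\ge n-r+\sum_B\Phi(B).
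\]
To every block whose hull contains a gap of $X$, assign one such gap. Since there are $r-1$ gaps, Lemma~\ref{la:counting} shows that $\sum_B\Phi(B)\ge-55(r-1)$. This proves the theorem, and with it Theorem~\ref{thm:main:vanishing}.
\end{proof}

\subsection{The top degree}\label{ssec:top}

We call a support a \emph{cluster} if its hull is covered by the hulls of $X(\sigma)$ for its elements $\sigma$ of degree at least $2$. Very few clusters contribute to the top degree.

\begin{proposition}\label{prop:clusters}
Let $\Sigma$ be a cluster. Then $\cod\cA(\Sigma)\ge1$, unless $\Sigma$ consists of a single cuspidal datum of degree $2$ or $3$.
\end{proposition}

\begin{proof}
Consider a quotient $I(\alpha_J)$ in Proposition~\ref{prop:decomposition}. Every character in $\Sigma$ forms an inversion with some segment of degree at least $2$, because its exponent lies in the hull of one. By Lemma~\ref{la:segment-codegree}, a segment of $m$ characters thus contributes at least $m+(1-m)=1$ to the bound in Lemma~\ref{la:induction}(1). All other segments have non-negative codegree. If there are several of them, then two have overlapping hulls, which yields a further inversion. Hence $\cod I(\alpha_J)\ge1$, unless $\Sigma$ is itself a segment with $(d,m)\in\{(2,1),(3,1),(2,2)\}$ and $J=L(\Sigma)$.

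It remains to treat $(d,m)=(2,2)$. We have to show that the residual class in degree $6$ for $\GL_4$ dies; compare~\cite{rohlfs-speh}. Let $\Sigma=\{\sigma_1,\sigma_2\}$ with $c(\sigma_1)>c(\sigma_2)$, and put $I=\pi(\sigma_1)\times\pi(\sigma_2)$. There is an exact sequence
\[
  0\longrightarrow\pi(\Sigma)\longrightarrow\cA(\Sigma)\longrightarrow I\longrightarrow0 ,
\]
in which $\cod\pi(\Sigma)\ge0$ and $\cod I\ge1$. It suffices to show that $h_0(\pi(\Sigma))\to h_0(\cA(\Sigma))$ is zero.

The Eisenstein series for $(\sigma_1,\sigma_2)$ have at most a simple pole along $s_1=s_2$. Therefore,
\[
  D\phi_s\big|_{s=0}\longmapsto D\big((s_1-s_2)E(\phi_s)\big)\big|_{s=0}
\]
defines a module homomorphism $I\to\cA(\Sigma)$. On the submodule $I_0=(\sigma_{1,\infty}\times\sigma_{2,\infty})\otimes\CC[\log\adet]$, it is the residue map onto $\pi(\Sigma)$. So the composition
\[
  h_0(I_0)\longrightarrow h_0(\pi(\Sigma))\longrightarrow h_0(\cA(\Sigma))
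\]
factors through $h_0(I)=0$.

Up to a twist, $\sigma_{1,\infty}\times\sigma_{2,\infty}$ equals $\DS_a\adet^{1/2}\times\DS_a\adet^{-1/2}$. This representation has two composition factors, namely the Speh representation and the tempered representation $\DS_{a+1/2}\times\DS_{a-1/2}$; see~\cite{speh-1981,badulescu-renard}. The computation in Lemma~\ref{la:segment-codegree} for $(d,m)=(4,1)$ applies to the latter. So the kernel of $I_0\to\pi(\Sigma)$ has codegree at least $1$. Hence the first map in the composition is surjective, and the second one is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main:top}]
Let $U\subset\RR$ be the union of the hulls of $X(\sigma)$ for all $\sigma\in\Sigma$ of degree at least $2$. For each connected component of $U$, the cuspidal data whose infinitesimal character lies in it form a cluster. The remaining elements of $\Sigma$ are characters, which we group into maximal runs. We obtain a partition $\Sigma_1,\ldots,\Sigma_t$ of $\Sigma$ into parts with disjoint hulls, and we order it without inversions.

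No link joins two different parts. Indeed, the members of a link of degree at least $2$ have overlapping hulls, and a run cannot cross the boundary of $U$. By Proposition~\ref{prop:factorization}, we have
\[
  \cA(\Sigma)\cong\cA(\Sigma_1)\times\cdots\times\cA(\Sigma_t).
\]
Each factor has non-negative codegree, since its cohomology is a summand of~\eqref{eq:franke-comparison}. Lemma~\ref{la:induction}(2) therefore yields
\[
  h_0\big(\cA(\Sigma);\lambda\big)\cong h_0\big(\cA(\Sigma_1);\mu_1\big)\otimes\cdots\otimes h_0\big(\cA(\Sigma_t);\mu_t\big).
\]

By Propositions~\ref{prop:runs} and~\ref{prop:clusters}, this vanishes unless every $\Sigma_j$ consists of a single cuspidal datum of degree at most $3$. Two neighboring characters lie in the same run if and only if the corresponding entries of $\lambda$ are equal. So the remaining supports correspond bijectively to the tilings $(\mu_1,\ldots,\mu_t)$ of $\lambda$, together with a choice for each $j$ of a cuspidal datum with infinitesimal character $X_{\mu_j}$.

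For fixed $j$, the sum of $h_0(\cA(\Sigma_j);\mu_j)$ over these choices is the cuspidal part of~\eqref{eq:franke-comparison} for $\mu_j$ and $i=0$. It equals $\cT(\mu_j)$. This holds by inspection in length $1$, by the Eichler--Shimura theorem in length $2$, and by definition in length $3$. Summing over all supports finishes the proof.
\end{proof}

\begin{corollary}\label{cor:top}
We have $\rmH^{\nu_n}(\SL_n(\ZZ),V_\lambda)=0$ if $n\ge3r(\lambda)-1$. For every $r\ge1$, there is a weight $\lambda$ with $r(\lambda)=r$ and $n=3r-2$ for which this group is nonzero. For $m\ge1$, we have
\[
  \rmH^{\nu_n}\big(\SL_n(\ZZ),\mathrm{Sym}^m\,\CC^n\big)\cong
  \begin{cases}\rmS_{m+2},&n=3;\\0,&n\ge4.\end{cases}
\]
\end{corollary}

\begin{proof}
By Section~\ref{ssec:cuspidal-data}, $\cT(\mu)\ne0$ implies that $\mu$ is strictly decreasing. Consider a tiling with nonzero contribution, and a maximal constant subsequence of $\lambda$. Its first entry may share a tile with the preceding entry of $\lambda$, and its last entry may share one with the following entry. All its other entries are tiles of length $1$, and so there is at most one of them. As $\lambda_1$ has no predecessor and $\lambda_n$ has no successor, we find that $n\le3r(\lambda)-2$.

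Conversely, put $a_j=10(r-j)$. The tiling $(a_1),(a_1,a_2),(a_2),\ldots,(a_{r-1},a_r),(a_r)$ has $3r-2$ entries, and it contributes a tensor power of $\rmS_{12}\ne0$.

Finally, $r(\lambda)=2$ for $\lambda=(m,0,\ldots,0)$. In a tiling with nonzero contribution, all entries after the second one are tiles of length $1$. This is impossible for $n\ge4$. For $n=3$, only the tiling $(m,0),(0)$ remains. It contributes $\rmS_{m+2}$, and its translate by $(1,1,1)$ contributes nothing.
\end{proof}

\end{document}
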